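# On the energy critical Schrödinger equation outside Lipschitz obstacles in 3D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the quintic Schrödinger equation with Dirichlet conditions is locally well posed in the energy space outside every non-trapping obstacle of $\mathbb R^3$ with Lipschitz boundary, and that small solutions scatter. When the obstacle is star-shaped and the equation is defocusing, all finite energy solutions are global and scatter. This covers every convex body, for instance a cube. No parametrix is used: both the $L^4_tL^\infty_x$ estimate and the control of the boundary come from virial identities.

## 1. Introduction

In $\mathbb R^3$, finite energy solutions of the defocusing quintic Schrödinger equation are global and scatter. This is due to Bourgain [2] for radial data and to Colliander, Keel, Staffilani, Takaoka and Tao [7] in general. Outside a smooth non-trapping obstacle, the Cauchy theory began with Burq, Gérard and Tzvetkov [3], and Planchon and Vega [18] reached all subquintic powers. The closest results at the critical power are the following.

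- Ivanovici and Planchon [11] proved local well-posedness, with scattering for small data, outside smooth non-trapping obstacles. They use spectral cluster estimates. Blair, Smith and Sogge [1] gave a second proof through an $L^4_tL^\infty_x$ estimate, obtained from a wave packet parametrix.
- Killip, Visan and Zhang [14] proved scattering for large data outside smooth strictly convex obstacles. See also Jao [12] for metric perturbations of $\mathbb R^3$, and Lafontaine and Laurent [15] for the wave equation.

Smoothness enters these works through the linear estimates. In [14] it also makes the domain look like a half-space at small scales, where [7] applies by reflection. A Lipschitz boundary has no such parametrix, and it need not flatten under magnification.

We remove the smoothness assumption from the main theorem of [11], and we treat large data outside all star-shaped Lipschitz obstacles. There are three steps.

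- The bilinear virial identity of [18], with a regularized weight as in Planchon [17], gives a bilinear $L^2$ estimate. It also gives an $L^4_tL^\infty_x$ bound at each frequency, which does not sum in $H^1$. We recover summability by applying this bound to a product of two waves on short time intervals, in the spirit of [19].
- For large data we use Bourgain's induction on energy. A frequency localized Morawetz estimate shows that an almost minimal counterexample exerts almost no force on the boundary over long stretches of time. By [7], its concentration times must then be very sparse.
- Sparseness allows us to close a frequency localized interaction Morawetz estimate, despite the lack of endpoint Strichartz estimates and of pointwise gradient bounds.

Frequency localized Morawetz estimates and the exclusion of cascades by mass conservation come from [7]. Our treatment of low frequencies is modelled on the long-time Strichartz estimates of Dodson [8] and Killip–Visan [13].

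**Remark 1.1.** One would like large data scattering for every non-trapping obstacle. We do not prove this. Our large data argument needs a Morawetz multiplier for the nonlinear equation.

## 2. Statement of results

An obstacle $\Theta$ is the closure of a bounded open set with Lipschitz boundary, such that $\Omega=\mathbb R^3\setminus\Theta$ is connected. The unit normal $n$ points into $\Omega$, and $\Delta$ is the Dirichlet Laplacian. The space $\dot H^1_0$ is the completion of $C_c^\infty(\Omega)$ for the norm $\|\nabla f\|_2$. With $F(u)=|u|^4u$, we study
$$i\partial_tu+\Delta u=\pm F(u),\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0. \tag{2.1}$$
A solution on $I$ is an element of $C(I;\dot H^1_0)\cap L^4_{loc}(I;L^\infty)$ that satisfies Duhamel's formula. It scatters if $e^{-it\Delta}u(t)$ converges as $t\to\pm\infty$.

Since rays are not defined, we call $\Theta$ *non-trapping* if for every $\chi\in C_c^\infty(\mathbb R^3)$,
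$$\|\chi(-\Delta-\mu^2\pm i0)^{-1}\chi\|_{L^2\to L^2}\le C_\chi\,\mu^{-1},\qquad \mu\ge1. \tag{2.2}$$
This holds for smooth obstacles without trapped rays (see [3]) and for star-shaped obstacles [5].

**Theorem 2.1.** *Let $\Theta$ be a non-trapping Lipschitz obstacle and $u_0\in\dot H^1_0$. For either sign, (2.1) has a unique solution on some interval $[-T,T]$, which depends continuously on $u_0$. If $\|\nabla u_0\|_2$ is small, the solution is global and scatters in $\dot H^1_0$. If $u_0\in H^1_0$, continuity and scattering hold in $H^1_0$.*

For the defocusing ($+$) sign, set $E(u)=\int\frac12|\nabla u|^2+\frac16|u|^6$.

**Theorem 2.2.** *Let $\Theta$ be a star-shaped Lipschitz obstacle. For every $u_0\in\dot H^1_0$, the defocusing equation has a unique global solution, and*
$$\|u\|_{L^4(\mathbb R;L^\infty(\Omega))}\le C(\Theta,E(u_0)).$$
*It scatters in $\dot H^1_0$, and in $H^1_0$ if $u_0\in H^1_0$.*

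We prove a more general, uniform statement. Call a smooth vector field $Y$ on $\mathbb R^3$, with bounded derivatives, *admissible* if for some $y\in\mathbb R^3$,
$$|Y|\le1,\qquad \nabla Y+{}^t\nabla Y\ge0,\qquad \Delta\operatorname{div}Y\le0,\qquad \operatorname{div}Y\le 3|x-y|^{-1}.$$
Let $\mathcal D_\kappa$ be the set of domains $\Omega$ for which some admissible field satisfies $Y\cdot n\ge\kappa>0$ a.e. on $\partial\Omega$. This set is invariant under dilations.

**Theorem 2.3.** *The conclusions of Theorem 2.2 hold for all $\Omega\in\mathcal D_\kappa$, with a bound that depends only on $\kappa$ and $E(u_0)$.*

To deduce Theorem 2.2, put
$$a_\mu(x)=(\mu^{-2}+|x|^2)^{1/2},\qquad \omega_\mu(x)=\mu^3\langle\mu x\rangle^{-7}.$$
Then
$$\nabla^2a_\mu\ge\mu^{-2}\omega_\mu,\qquad -\Delta^2a_\mu=15\,\omega_\mu, \tag{2.3}$$
and each $\nabla a_\mu(\cdot-y)$ is admissible. Every Lipschitz obstacle has a field $Y_0\in C_c^\infty$ with $Y_0\cdot n\ge1$. If $\Theta$ is star-shaped about $0$, then $x\cdot n\ge0$. By (2.3), $\frac12(\nabla a_1+\varepsilon Y_0)$ is admissible for small $\varepsilon$, so $\Omega\in\mathcal D_{\varepsilon/2}$.

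## 3. Space-time estimates

Fix a smooth nonincreasing $\varphi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $\lambda\in2^{\mathbb Z}$, let $P_{\le\lambda}=\varphi(\sqrt{-\Delta}/\lambda)$, $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $P_{>\lambda}=1-P_{\le\lambda}$. We write $u_\lambda=P_\lambda u$, and so on. A function has *frequency $\lambda$* if its spectral support for $\sqrt{-\Delta}$ lies in $[\lambda/2,2\lambda]$.

The Dirichlet heat kernel is dominated by the free one. Hence [9], for $\psi\in C_c^\infty(\mathbb R)$ and every $M$, the kernel $k$ of $\psi(-\Delta/\lambda^2)$ satisfies, uniformly in $\Omega$,
$$|k(x,y)|\lesssim\lambda^3\langle\lambda(x-y)\rangle^{-M},\qquad \int\langle\lambda(x-y)\rangle^{M}|\nabla_yk|^2\,dy\lesssim\lambda^5. \tag{3.1}$$
In particular the Bernstein inequalities hold. The second bound follows from the first and from
$$\|g\nabla f\|_2^2\le4\|f\nabla g\|_2^2+2\int|g|^2|f||\Delta f|, \tag{3.2}$$
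which is an integration by parts for $f$ in the domain of $\Delta$.

**Theorem 3.1.** *Assume that $\Theta$ is non-trapping or that $\Omega\in\mathcal D_\kappa$. If $u=e^{it\Delta}f$ and $v=e^{it\Delta}g$ have frequencies $\lambda\ge\mu$, then*
$$\big\||v||\nabla u|+|u||\nabla v|+\lambda|uv|\big\|_{L^2(\mathbb R\times\Omega)}\lesssim\lambda^{-1/2}\|\nabla f\|_2\|\nabla g\|_2. \tag{3.3}$$
*Moreover, for all $f\in\dot H^1_0$,*
$$\|e^{it\Delta}f\|_{L^4(\mathbb R;L^\infty)}\lesssim\|\nabla f\|_2. \tag{3.4}$$
*In the second case the constants depend only on $\kappa$.*

### 3.1 Virial identities

On a Lipschitz domain, $f\mapsto\partial_nf$ is bounded from the domain of $\Delta$ to $L^2(\partial\Omega)$, and Rellich's identity holds ([16, Ch. 5], [4, §5]):
$$2\operatorname{Re}\int\Delta\bar f\;Y\cdot\nabla f=\int\big(\operatorname{div}Y|\nabla f|^2-2\operatorname{Re}\nabla Y(\nabla f,\nabla\bar f)\big)-\int_{\partial\Omega}Y\cdot n\,|\partial_nf|^2.$$
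Let $(i\partial_t+\Delta)v=G$ on a compact interval, with $v\in C_tH^1_0$ and $G\in L^1_tH^1_0$. Set $\rho_v=|v|^2$, $p_v=2\operatorname{Im}(\bar v\nabla v)$ and
$$\mathcal G_Y=2\operatorname{Re}\int\bar G\,(2Y\cdot\nabla v+v\operatorname{div}Y),\qquad \mathcal B_Y=2\int_{\partial\Omega}Y\cdot n\,|\partial_nv|^2 .$$
Then $\partial_t\rho_v+\operatorname{div}p_v=2\operatorname{Im}(\bar vG)$ and
$$\frac d{dt}\int Y\cdot p_v=\int\big(4\operatorname{Re}\nabla Y(\nabla v,\nabla\bar v)-\rho_v\,\Delta\operatorname{div}Y\big)+\mathcal B_Y+\mathcal G_Y. \tag{3.5}$$
One first proves this for $v_{\le\lambda}$. Taking $Y=Y_0$ shows that $\partial_nv_{\le\lambda}$ is Cauchy in $L^2_tL^2(\partial\Omega)$, so one may let $\lambda\to\infty$. If $\Omega\in\mathcal D_\kappa$ and $Y$ is the associated field, we get
$$\kappa\|\partial_nv\|^2_{L^2_tL^2(\partial\Omega)}\lesssim\sup_t\|v\|_2\|\nabla v\|_2+\int\max(-\mathcal G_Y,0)\,dt. \tag{3.6}$$
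For admissible $Y$, a term $F(v)$ in $G$ contributes $\frac43\int|v|^6\operatorname{div}Y\ge0$ to $\mathcal G_Y$. Any term $R$ contributes $O(\|R\|_2\|\nabla v\|_2)$, by Hardy's inequality.

Let $w$ be a second such function, with source $G'$. For $a=a_\mu$, set
$$\mathcal I=\iint\nabla a(x-y)\cdot\big(p_v(x)\rho_w(y)-\rho_v(x)p_w(y)\big),\qquad \Gamma=\nabla v(x)w(y)-v(x)\nabla w(y).$$
Using (3.5) with $Y_y=\nabla a(\cdot-y)$ and the equations for $\rho_v,\rho_w$, we obtain the identity of [18]:
$$\mathcal I'=4\iint\big(\nabla^2a(\Gamma,\bar\Gamma)-\Delta^2a\,\rho_v(x)\rho_w(y)\big)+\mathcal R+\mathcal R^*. \tag{3.7}$$
Here $a$ is evaluated at $x-y$,
$$\mathcal R=\int\Big(\rho_w(y)(\mathcal B_{Y_y}+\mathcal G_{Y_y})+2\operatorname{Im}(\bar wG')(y)\int Y_y\cdot p_v\Big)dy,$$
and $\mathcal R^*$ is obtained by exchanging $v$ and $w$.

### 3.2 The boundary term

We claim that a linear solution $u=e^{it\Delta}f$ of frequency $\lambda$ satisfies
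$$\|\partial_nu\|^2_{L^2(\mathbb R\times\partial\Omega)}\lesssim\lambda\|f\|_2^2. \tag{3.8}$$
For $\Omega\in\mathcal D_\kappa$, this is (3.6).

Suppose that $\Theta$ is non-trapping. Let $\Pi$ be the spectral resolution of $-\Delta$, and put $m(\mu)=\chi\Pi'(\mu^2)\chi$. By Stone's formula and (2.2), $\|m(\mu)\|\lesssim\mu^{-1}$ for $\mu\ge1$. The cut-off resolvent is meromorphic in $\mu\in\mathbb C$ and has no nonzero real pole [10, Ch. 4]. Bernstein's inequality gives $\|\chi\Pi([0,\mu^2])\chi\|\lesssim\mu^3$, which forces $m(\mu)=O(\mu)$ at $0$. Kato's smoothing theorem therefore yields
$$\|\chi u\|^2_{L^2_{t,x}}\lesssim\lambda\langle\lambda\rangle^{-2}\|f\|_2^2 .$$
Applying this also to $\Delta u$ and using (3.2), we find $\|\chi\nabla u\|^2_{L^2_{t,x}}\lesssim\lambda\|f\|_2^2$. Now (3.5) with $Y=Y_0$ gives (3.8).

### 3.3 Proof of the bilinear estimate

Normalize $\|f\|_2=\|g\|_2=1$, and let $V=(\omega_\mu*|v|^2)^{1/2}$, with $v$ extended by zero. By (3.1), $|v|+\mu^{-2}|\Delta v|\lesssim V$. Since $\omega_\mu*\omega_\mu\lesssim\omega_\mu$, differentiation and (3.2) give
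$$\mu\,(\omega_\mu*|\nabla v|^2)^{1/2}+\mu|\nabla V|+|\Delta V|+|\partial_tV|\lesssim\mu^2V,\qquad V(x)\lesssim\langle\mu(x-y)\rangle^4V(y). \tag{3.9}$$
Integrate (3.7) for the pair $(u,v)$. By (2.3) and (3.8),
$$\iiint\omega_\mu(x-y)\big(\mu^{-2}|\Gamma|^2+|u(x)v(y)|^2\big)\,dx\,dy\,dt\lesssim\lambda .$$
With (3.9), this gives $\|V\nabla u\|_{L^2_{t,x}}\lesssim\mu\lambda^{1/2}$.

Next, $u(x)=\lambda^{-2}\int\nabla_yk(x,y)\cdot\nabla u(y)\,dy$ for a kernel as in (3.1). Hence $\lambda\|Vu\|_2\lesssim\|V\nabla u\|_2$, and
$$\lambda\|Vu\|_{L^2_{t,x}}+\|V\nabla u\|_{L^2_{t,x}}\lesssim\mu\lambda^{1/2}. \tag{3.10}$$
Finally, (3.2) gives $\|u\nabla v\|_2\lesssim\|V\nabla u\|_2+\mu\|Vu\|_2$. This proves (3.3). Taking $v=u$ and using Bernstein's inequality, we get
$$\|u\|_{L^4L^\infty}\lesssim\lambda^{3/4}\|u\|_{L^4_{t,x}}\lesssim\lambda\|f\|_2. \tag{3.11}$$

### 3.4 End of the proof of Theorem 3.1

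It suffices to prove
$$\|uv\|_{L^2L^\infty}\lesssim(\mu/\lambda)^{1/4}\,\lambda\mu. \tag{3.12}$$
Indeed, (3.4) then follows by expanding $(e^{it\Delta}f)^2$ in frequencies and applying Schur's test. By (3.11), we may assume $\mu\ll\lambda$.

Let $\phi=Vu$ and $G=(i\partial_t+\Delta)\phi$. By (3.9) and (3.10),
$$\|\phi\|_{L^2_{t,x}}\lesssim\mu\lambda^{-1/2},\qquad \|G\|_{L^2_{t,x}}\lesssim\mu^2\lambda^{1/2}.$$
Let $\tilde P=P_{\lambda/2}+P_\lambda+P_{2\lambda}$, with kernel $k$. Then
$$(\phi-\tilde P\phi)(x)=\int k(x,y)\,(V(x)-V(y))\,u(y)\,dy=O\big(\tfrac\mu\lambda\|\phi\|_\infty\big),$$
so $\|uv\|_\infty\lesssim\|\phi\|_\infty\lesssim\|\tilde P\phi\|_\infty$.

Take an interval $J$ of length $\tau=(\lambda\mu)^{-1}$. Apply (3.11) and Duhamel's formula, and average over the initial time in $J$:
$$\|\tilde P\phi\|_{L^2(J;L^\infty)}\lesssim\tau^{1/4}\lambda\big(\tau^{-1/2}\|\phi\|_{L^2(J\times\Omega)}+\tau^{1/2}\|G\|_{L^2(J\times\Omega)}\big).$$
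Square summation over a partition of $\mathbb R$ gives the bound $\tau^{1/4}\lambda\mu^{3/2}$, which is (3.12). ∎

## 4. Local existence

On a time interval, let
$$\|u\|_Z=\|u\|_{L^4L^\infty},\qquad \|u\|_W=\sup_\lambda\lambda^{-1/2}\|u_\lambda\|_{L^\infty_{t,x}},$$
$$\|u\|_X=\|\nabla u\|_{L^\infty L^2}+\|\nabla(i\partial_t+\Delta)u\|_{L^1L^2}.$$
By Duhamel's formula and Minkowski's inequality, (3.3), (3.4) and (3.11) hold with $X$ norms on the right. Likewise $\sum_\lambda\|u_\lambda\|_X^2\lesssim\|u\|_X^2$. Moreover,
$$\|\nabla F(u)\|_{L^1L^2}\lesssim\|u\|_Z^4\|\nabla u\|_{L^\infty L^2},$$
$$\|\nabla(F(u)-F(v))\|_{L^1L^2}\lesssim(\|u\|_Z+\|v\|_Z)^3(\|u\|_X+\|v\|_X)\|u-v\|_X .$$
As in [1], the Duhamel map is therefore a contraction on $\{\|u\|_X\le2\|\nabla u_0\|_2,\ \|u\|_Z\le2\delta\}$, provided that $\|e^{it\Delta}u_0\|_Z\le\delta$ and $\delta$ is small in terms of $\|\nabla u_0\|_2$. This holds on a short interval, and on $\mathbb R$ for small data.

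The same bounds give uniqueness and continuous dependence, and they also hold with $H^1_0$ norms. If $\|u\|_{Z([0,T))}<\infty$, then $e^{-it\Delta}u(t)$ converges as $t\to T$, so the solution extends or scatters. This proves Theorem 2.1. Energy is conserved, as one sees by differentiating $E(u_{\le\lambda})$ and letting $\lambda\to\infty$.

Iterating the difference estimate on intervals of small $Z$ norm gives the usual stability statement.

**Lemma 4.1.** *Let $0\in I$ and $\|\tilde u\|_{X(I)}\le M$. Suppose that $\tilde u$ solves (2.1) up to an error of size $\varepsilon$ in $L^1\dot H^1_0$, and that $\|\nabla(u_0-\tilde u(0))\|_2\le\varepsilon\le\varepsilon(M)$. Then the solution with data $u_0$ exists on $I$, and $\|u-\tilde u\|_X\le C(M)\varepsilon$.*

We also need to know that low frequency data do not create high frequency bubbles.

**Lemma 4.2.** *Let $v^k$ be solutions on $\Omega_k\in\mathcal D_\kappa$, bounded in $X(I_k)$ with $0\in I_k$. If $\|\nabla P_{>\varepsilon_k}v^k(0)\|_2\to0$ for some $\varepsilon_k\to0$, then $\|v^k_{>1}\|_{W(I_k)}\to0$.*

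*Proof.* Fix $T$. By Bernstein's inequality and the local theory, $\|v^k\|_{Z([-T,T])}\to0$, and $v^k(\tau)-v^k(0)\to0$ in $\dot H^1_0$ uniformly for $|\tau|\le T$.

Apply Lemma 4.1 to the time translates of $v^k$. For large $k$, $v^k$ extends to $I_k+[-T,T]$ with a $Z$ bound independent of $T$. Also $v^k(t+\tau)-v^k(t)\to0$ in $\dot H^1_0$, uniformly for $t\in I_k$ and $|\tau|\le T$.

If $\|v^k_{>1}\|_W\ge c$ along a subsequence, it follows that $\|v^k(t)\|_\infty\gtrsim c$ on an interval of length $2T$. This contradicts the $Z$ bound when $T$ is large. ∎

## 5. Scattering for large data

We prove Theorem 2.3. Let $\mathcal N(u,I)=\|\nabla F(u)\|_{L^1(I;L^2)}$. Let $\Lambda(E)$ be its supremum over all $\Omega\in\mathcal D_\kappa$ and all solutions of energy at most $E$ on compact intervals. By Section 4, it suffices to show that $\Lambda$ is always finite.

Assume instead that $E_c=\sup\{E:\Lambda(E)<\infty\}$ is finite. From now on energies are at most $E_c+1$, and constants may depend on $E_c$ and $\kappa$. We freely rescale solutions and domains together. The quantities
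$$A_\lambda(I)=\lambda^3\|u_\lambda\|^4_{L^4(I\times\Omega)}$$
are invariant under this rescaling.

### 5.1 Frequency localization

Call $I$ *elementary* if $\mathcal N(u,I)=1$. Then $\|u\|_{X(I)}\lesssim1$ and $\sum_\lambda A_\lambda(I)\lesssim1$. Lemma A.1 of the Appendix gives, for every $L$,
$$1\lesssim\|u_{\le L}\|_Z^4+\big\||u_{>L}|^4\nabla u\big\|_{L^1L^2}\lesssim L^2|I|+\|u_{>L}\|_W^{1/8}.$$
Choose $L^2|I|$ to be a small constant, and note that $\|\partial_tu_\lambda\|_\infty\lesssim\lambda^{5/2}$. We obtain a frequency $N$, a point $x_0$, and a subinterval of $I$ of length $cN^{-2}$ on which
$$|u_N(t,x_0)|\ge cN^{1/2},\qquad \int_{|x-x_0|\le C/N}|u(t)|\,dx\ge cN^{-5/2}. \tag{5.1}$$
The second bound follows from the first, (3.1) and $\|u\|_6\lesssim1$. In particular $A_N(I)\gtrsim1$. We fix one such *bubble* in each elementary interval.

**Lemma 5.1.** *For each $\eta>0$ there is a dyadic integer $k$ with the following property. Suppose that $E(u)\le E_c+1/k$ and that $I_j$, $|j|\le k$, are consecutive elementary intervals with frequencies $N_j$. Then $\|\nabla u_{\le N_0/k}(t)\|_2\le\eta$ on $I_{-1}\cup I_0\cup I_1$.*

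*Proof.* Otherwise there are counterexamples $u^k$, $k\to\infty$, and we may assume that the bound fails at $t=0$. By the pigeonhole principle and rescaling, there are $\varepsilon_k\to0$ such that $[\varepsilon_k,\varepsilon_k^{-1}]\subset[2N_0/k,N_0]$ and this spectral band carries $o(1)$ of $\|\nabla u^k(0)\|_2^2$. Thus
$$u^k(0)=v_0^k+w_0^k+o(1),$$
with spectral supports in $[0,\varepsilon_k]$ and $[\varepsilon_k^{-1},\infty)$, and $\|\nabla v_0^k\|_2\ge\eta$. Also $\liminf\|\nabla w_0^k\|_2>0$, since otherwise Lemma 4.2 on $I_{-1}\cup I_0\cup I_1$ would contradict (5.1).

We have $\|v_0^kw_0^k\|_3\le\|v_0^k\|_\infty\|w_0^k\|_3\to0$, so the energies of the two pieces add up to $E(u^k)+o(1)$. Both are therefore at most $E_c-c$. The corresponding solutions $v^k,w^k$ are global and bounded in $X(\mathbb R)$.

Lemma 4.2 gives $\|v^k_{>1}\|_W\to0$. Conservation of mass gives $\|w^k_{\le K}\|_W\lesssim K\varepsilon_k\to0$ for $K\sim\varepsilon_k^{-1/2}$. Splitting $v^k$ and $w^k$ at these frequencies and applying Lemma A.1, we get
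$$\|\nabla(F(v^k+w^k)-F(v^k)-F(w^k))\|_{L^1L^2}\lesssim\mathcal T(v^k,w^k,v^k)+\mathcal T(v^k,w^k,w^k)\to0.$$
By Lemma 4.1, $u^k$ is bounded in $X(\mathbb R)$. This is impossible, because it has $2k+1$ elementary intervals. ∎

A *chain* is a sequence of solutions $u^k$ on $\Omega_k\in\mathcal D_\kappa$, with $\limsup E(u^k)\le E_c$, together with consecutive elementary intervals $I^k_j$, $|j|\le J_k$, where $J_k\to\infty$. Chains exist by the definition of $E_c$. For a finite interval $B\subset\mathbb Z$, write $I^k_B=\bigcup_{j\in B}I^k_j$.

By Lemma 5.1 and (5.1), neighbouring frequencies are comparable. After rescaling and extraction, the frequency of $I^k_j$ equals a fixed $N_j$ for large $k$, with $N_0=1$. We may also assume that $A_\lambda(I_j^k)$ converges and that $|I_j^k|$ converges in $(0,\infty]$. Lemma 5.1 becomes
$$\limsup_k\|\nabla u^k_{\le N}\|_{L^\infty(I^k_j;L^2)}\le\eta\qquad\text{if }N\le N_j/C(\eta). \tag{5.2}$$

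We may *recentre* a chain along any sequence of indices $j_m$. This means shifting indices by $j_m$, rescaling by $N_{j_m}$, taking $k=k(m)$ large and extracting again.

A chain is *normalized* if $N_j\ge1$ for all $j\ge0$. To normalize a chain, recentre it at a minimum of $N_j$ over $|j|\le m$, and reverse time if necessary.

A chain is *sparse* if there is $S_0$ such that $|I^k_{[j,j+S_0]}|\to\infty$ for every $j$. Normalization preserves this property.

### 5.2 Low frequencies over long times

For a solution on a compact interval $I$, write $l=u_{\le1}$ and $v=u_{>1}$. Let $\mathcal Q_\nu$ be the partition of $I$ by the grid $\nu^{-2}\mathbb Z$. Put
$$h_Q=\|v\|^5_{L^5(Q\times\Omega)},\qquad H_r=\sum_{Q\in\mathcal Q_1}h_Q^r,$$
$$\|l\|_{S}=\|P_{1/2}l\|_{L^4_{t,x}}+\Big(\sum_{Q\in\mathcal Q_1}\|l\|^4_{L^\infty(Q\times\Omega)}\Big)^{1/4}+\sup_\nu\Big(\nu^{-1}\sum_{Q\in\mathcal Q_\nu}\|\partial_nP_\nu l\|^2_{L^\infty(Q;L^2(\partial\Omega))}\Big)^{1/2}.$$
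Since $|u_\lambda|\lesssim\lambda^{1/2}$, summing two geometric series gives $|v|^5\lesssim\sup_{\lambda>1}\lambda^{1/2}|u_\lambda|^4$. Hence
$$h_Q\lesssim\sum_{\lambda>1}\lambda^{-5/2}A_\lambda(Q). \tag{5.3}$$

**Lemma 5.2.** *There is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$ and $r\in\{1,\frac43\}$.*

*(a) If $\|\nabla l(t_0)\|_2\le\delta$ for some $t_0\in I$, and $H_r\le\delta^r$, then $\|l\|_S\lesssim\delta$.*

*(b) If $\|\nabla l\|_2\le\delta$ throughout $I$, then $I$ splits into at most $1+\delta^{-r}H_r$ intervals, on each of which $\|l\|_S\lesssim\delta$.*

*Proof.* First, $\|e^{it\Delta}f\|_S\lesssim\|\nabla f\|_2$ when $f$ has spectral support in $[0,2]$. This follows from (3.4), (3.8) and (3.11), applied to $f$ and $\Delta f$, and from Sobolev embedding in time on each $Q$. Consequently, for such $f_i$ and disjoint intervals $J_i$,
$$\Big\|\sum_i1_{J_i}e^{it\Delta}f_i\Big\|_S^2\lesssim\sum_i\|\nabla f_i\|_2^2. \tag{5.4}$$
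Write
$$F(u)=F(l)+G_1+G_2,\qquad |G_1|\lesssim|v||l|^4,\qquad |G_2|\lesssim|v|^5. \tag{5.5}$$
Since $\|v\|_2\lesssim1$, the norm of $P_{\le1}(F(l)+G_1)$ in $L^1\dot H^1_0$ is $O(\|l\|_Z^4)$.

For $G_2$ we use the Christ–Kiselev argument [6]. Let $\sigma_r$ be the measure with density $h_Q^{r-1}\|v(t)\|_5^5$ on $Q\in\mathcal Q_1$. Its total mass is $H_r$, and $\sum_Qh^r_{Q\cap J}\le\sigma_r(J)$ for each interval $J$. By duality with the second term of the $S$ norm,
$$\Big\|\nabla\int_Je^{-is\Delta}P_{\le1}G_2\,ds\Big\|_2\lesssim\sigma_{4/3}(J)^{3/4}.$$
In case (a) we have $H_{4/3}\le\delta^{4/3}$ for either $r$, and we may assume that $t_0$ is the left endpoint. Bisect $I$ repeatedly with respect to $\sigma_{4/3}$. Up to a $\sigma_{4/3}$-null set, $[t_0,t]$ is the union of the left siblings of the intervals containing $t$. Generation $i$ thus contributes to the Duhamel term a sum as in (5.4), with at most $2^i$ terms of size $2^{-3i/4}\delta$.

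Summing over $i$ gives $\|l\|_Z\le\|l\|_S\lesssim\delta+\|l\|_Z^4$, and (a) follows by continuity. For (b), cut $I$ into intervals of $\sigma_r$-measure at most $\delta^r$. ∎

By scaling, the lemma applies with any frequency $N$ in place of $1$.

### 5.3 Absence of cascades

For a normalized chain, set $A^\infty_\lambda=\sup_J\lim_kA_\lambda(I^k_{[0,J]})$.

**Lemma 5.3.** *Consider a normalized chain. Let $r=1$, or let $r=\frac43$ and assume that the chain is sparse. Then*
$$D_N=\sum_{\lambda>N}(N/\lambda)^{5r/2}A_\lambda^\infty$$
*cannot be finite for all $N$.*

*Proof.* Suppose it is. Since $A_{N_j}(I_j^k)\gtrsim1$, we have $N_j\to\infty$.

For the cut at frequency $N$ on $I^k_{[0,J]}$, the rescaled quantity $H_r$ satisfies $\limsup_kH_r\lesssim D_N$. For $r=1$ this is (5.3). For $r=\frac43$, Hölder's inequality gives, after rescaling,
$$h_Q^{4/3}\lesssim\Big(\sum_{\lambda>1}\lambda^{-10/3}A_\lambda(Q)\Big)\Big(\sum_\lambda A_\lambda(Q)\Big)^{1/3}.$$
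The last factor is bounded for large $k$, by sparseness.

By (5.2) and Lemma 5.2(b), $A^\infty_{N/2}\lesssim\delta^4+\delta^{4-r}D_N$ for $N\le N(\delta)$. Since $D_{N/2}=2^{-5r/2}(D_N+A_N^\infty)$, it follows that
$$D_{N/2}\le2^{-2r}D_N+C\delta^4$$
for small $\delta$ and small $N$. Thus $D_N\to0$ as $N\to0$.

Now apply Lemma 5.2(a) with $t_0\in I^k_J$. For $J$ and then $k$ large, (5.2) gives $\|l\|_S\lesssim D_N^{1/r}$. Hence $A^\infty_{N/2}\lesssim D_N^{4/r}=o(D_N)$. The recursion improves to $D_{N/2}\le2^{-2r}D_N$ for small $N$, so $D_N^{1/r}\lesssim N^2$.

Consider $M_N(t)=\langle P_{>N}u^k,u^k\rangle$. In the rescaled variables its derivative is $2\operatorname{Im}\langle F(u)-F(v),v\rangle$. We have $F(u)-F(v)=F(l)+O(|v|^4|l|+|v||l|^4)$ and $|\langle F(l),v\rangle|\lesssim\|\nabla F(l)\|_2$. Undoing the scaling, the variation of $M_N$ on $I^k_{[0,J]}$ is therefore at most
$$CN^{-2}\big(\|l\|_SH_r^{1/r}+\|l\|_S^4\big)\lesssim N^2.$$
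By (5.1), $M_N\ge c$ at some time in $I_0^k$. For fixed $N$, (5.2) shows that $M_N$ is arbitrarily small on $I^k_J$ when $J$ and $k$ are large. Taking $N$ small gives a contradiction. ∎

### 5.4 Reduction to a sparse chain

We need a trace inequality. If $Y$ is the field associated with $\Omega\in\mathcal D_\kappa$, then
$$\kappa\int_{\partial\Omega}|\phi|^2\le-\int_\Omega\operatorname{div}(|\phi|^2Y)\le2\|\phi\|_3\|\nabla\phi\|_{3/2}.$$
By Sobolev's inequality,
$$\|\phi\|_{L^2(\partial\Omega)}\lesssim\|\nabla\phi\|_{L^{3/2}(\mathbb R^3)}. \tag{5.6}$$

**Proposition 5.4.** *There is a sparse chain.*

*Proof.* **Step 1.** Take a normalized chain and work on $I=I^k_{[0,J]}$, with $k$ large. Fix a small $\delta$. Given $\mu$, remove the intervals with $N_j\le C_\delta\mu$, each of which contributes $O(1)$ to $A_\mu$. On the remaining components, Lemma 5.1 allows us to apply Lemma 5.2(b) at frequency $2\mu$ with $r=1$. By (5.3),
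$$A_\mu(I)\lesssim1+\#\{0\le j\le J:N_j\le C_\delta\mu\}+\delta^3\sum_{\lambda>\mu}(\mu/\lambda)^{5/2}A_\lambda(I).$$
Multiply by $(N/\mu)^{5/4}$, sum over $\mu>N$, and absorb the last term:
$$\sum_{\lambda>N}(N/\lambda)^{5/4}A_\lambda(I)\lesssim1+\sum_{j=0}^J(N/N_j)^{5/4}. \tag{5.7}$$
Lemma 5.3 with $r=1$ now implies $\sum_{j\ge0}N_j^{-1}=\infty$.

**Step 2.** Take $N$ small and rescale it to $1$. The source $G=P_{>1}F(u)$ of $v$ satisfies, by (5.5),
$$\|G-F(v)\|_2\lesssim\|l\|_\infty\|v\|_8^4+\|l\|_\infty^4+\|v\|_5^5 .$$
Here $\|l\|_\infty\lesssim1$, and $\|l\|_Z^4\lesssim1+H_1$ by Lemma 5.2(b). Bernstein's inequality gives $\|v\|_{L^4L^8}\lesssim\sum_{\lambda>1}\lambda^{-3/8}A_\lambda^{1/4}$. Therefore
$$\|G-F(v)\|_{L^1L^2}\lesssim1+\sum_{\lambda>1}\lambda^{-5/4}A_\lambda .$$
Apply (3.6) and (5.7), and undo the scaling. For $J$ large in terms of $N$,
$$\|\partial_nu^k_{>N}\|^2_{L^2(I\times\partial\Omega)}\lesssim N^{-1}+N^{1/4}\sum_{j=0}^JN_j^{-5/4}\lesssim N^{1/4}\sum_{j=0}^JN_j^{-1}.$$
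Given $m$, and $J$ larger still, the pigeonhole principle gives $j\in[m,J-m]$ with
$$N_j\|\partial_nu^k_{>N}\|^2_{L^2(I^k_{[j-m,j+m]}\times\partial\Omega)}\lesssim mN^{1/4}.$$
Choose $N=2^{-m}$ and recentre at these indices. In the new chain there are $\varepsilon_k\to0$ such that, for every $B$,
$$\|\partial_nu^k_{>\varepsilon_k}\|_{L^2(I^k_B\times\partial\Omega_k)}\to0. \tag{5.8}$$

**Step 3.** Suppose that $|I^k_B|$ stays bounded. We show that $\#B\le C$, with $C$ independent of $B$. Translate time so that the intervals converge.

Extended by zero, $v^k=u^k_{>\varepsilon_k}$ solves in $\mathbb R^3$
$$(i\partial_t+\Delta_{\mathbb R^3})v^k=F(u^k)-P_{\le\varepsilon_k}F(u^k)+\partial_nv^k\,dS,$$
where $dS$ is surface measure on $\partial\Omega_k$. By Bernstein's inequality, $u^k-v^k$ and $P_{\le\varepsilon_k}F(u^k)$ tend to zero uniformly. By (5.6) and (5.8), the last term tends to zero in $L^2_tH^{-1}_{loc}$, uniformly under translations.

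Let $x_j^k$ be the centre of the bubble in $I^k_j$. After extraction, $u^k(t,x_j^k+\cdot)$ converges to some $U_j$ in $L^q_{loc}$, $q<6$, locally uniformly in time. The limit solves the defocusing equation in $\mathbb R^3$ and belongs to $L^\infty\dot H^1\cap L^4L^\infty$. It therefore belongs to $C\dot H^1\cap L^{10}_{t,x}$. The theorem of [7] states that such a solution has $\|U_j\|_{L^{10}_{t,x}}\le C(E(U_j))$, with $C$ nondecreasing.

After a further extraction, group the indices according to whether $x_i^k-x_j^k$ converges or tends to infinity. Within a group, the limits are translates of one solution $U$. By (5.1), each index of the group contributes at least $c$ to $\|U\|_{L^{10}}^{10}$, on disjoint time intervals. Hence each group has bounded size.

Also by (5.1), $E(U)\ge c$. The energies of distinct groups add up to at most $E_c$, by weak lower semicontinuity. So the number of groups is bounded, and the chain is sparse. ∎

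### 5.5 End of the proof of Theorem 2.3

Take a sparse normalized chain. Constants may now depend on $S_0$. We prove that for all small $N$ and all $J$,
$$\limsup_k\,N^3\|u^k_{>N}\|^4_{L^4(I^k_{[0,J]}\times\Omega_k)}\lesssim1. \tag{5.9}$$
This gives $A_\lambda^\infty\lesssim(\lambda/N)^3$ for $\lambda\ge4N$. Since $\frac{10}3>3$, it contradicts Lemma 5.3 with $r=\frac43$, and so proves the theorem.

Rescale $N$ to $1$ and take $k$ large. By (5.2), we may assume $\|\nabla l\|_2\le\delta_0$ and $\|v\|_2\le\eta$ on $I=I^k_{[0,J]}$, where $\eta\to0$ with $N$. We also have
$$\|u\|^4_{Z(Q)}\lesssim\nu^{-1/2}\qquad(Q\in\mathcal Q_\nu,\ \nu\le2). \tag{5.10}$$
If $\nu^{-1/2}\ge J+1$, this follows from $\|u\|^4_{Z(I)}\lesssim J+1$. For the finitely many other $\nu$, it follows from sparseness.

With $\Gamma$ formed from the pair $(v,v)$, define
$$b(t)=\iint\omega_1(x-y)\rho_v(x)\rho_v(y),\qquad K=\|v\|^4_{L^4(I\times\Omega)}+\sum_{Q\in\mathcal Q_1}\sup_Qb<\infty .$$
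Let $G=P_{>1}F(u)$. Suppose that $e(t)$ bounds both $\|\operatorname{Im}(\bar vG)\|_1$ and $-\mathcal G_Y$, for every admissible $Y$. Since
$$p_v(x)\rho_v(y)-\rho_v(x)p_v(y)=2\operatorname{Im}\big(\overline{v(x)v(y)}\,\Gamma\big),$$
we have $|b'|\lesssim b+\iint\omega_1|\Gamma|^2+\eta^2e$. Moreover $\sum_Q\sup_Qb\lesssim\eta^4+\int_I(b+|b'|)$.

Integrate (3.7) with $\mu=1$ to bound this sum, and with $\mu\to\infty$ to bound $\|v\|_{L^4}^4$. Estimating the boundary terms by (3.6), we obtain
$$K\lesssim\eta\Big(1+\int_Ie\,dt\Big). \tag{5.11}$$
It remains to find such an $e$ with $\int_I e\lesssim1+K$.

**The error terms.** By (5.5),
$$G=F(v)+F'(v)l-P_{\le1}G_2+R,\qquad \|R\|_2\lesssim\|l\|_\infty^4+\big\||v|^3l^2\big\|_2,$$
where $F'$ is the real derivative. The term $R$ contributes $O(\|R\|_2)$ to $e$.

For $P_{\le1}G_2$, integrate by parts to move the derivative off $v$. On every unit ball, the $L^2$ norm of $v$ is $O(b^{1/4})$ and that of $\operatorname{div}Y$ is $O(1)$. By (3.1), this term contributes $O(b^{1/4}\|v\|_5^5)$.

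Since $F$ is a gradient, $\operatorname{Re}(\overline{F'(v)l}\,\nabla v)=\operatorname{Re}(\bar l\,\nabla F(v))$. After an integration by parts, the contribution of $F'(v)l$ to $\mathcal G_Y$ is bounded by
$$C\int|v|^5\big(|\nabla l|+|l|\operatorname{div}Y\big).$$
We have $C|v|^5|l|\le\frac43|v|^6+C'|v|^2|l|^4$. The first part is absorbed by the contribution of $F(v)$. The second gives $O(\|l\|_\infty^4)$ by Hardy's inequality. The contribution of $F'(v)l$ to $\|\operatorname{Im}(\bar vG)\|_1$ is $O(\|l\|_\infty\|v\|_5^5)$.

The gradient $\nabla l$ may be unbounded near the boundary. However, the zero extension of $f=P_\nu l$ satisfies
$$(\nu^2-\Delta_{\mathbb R^3})f=(\nu^2-\Delta)f-\partial_nf\,dS .$$
Invert $\nu^2-\Delta_{\mathbb R^3}$. By the dual of (5.6) and the Calderón–Zygmund inequality, $\nabla f=f_1+f_2$ with
$$\|f_1\|_\infty\lesssim\nu\|l\|_\infty,\qquad \|f_2\|_3\lesssim\|\partial_nf\|_{L^2(\partial\Omega)} .$$
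We may therefore take
$$e\lesssim\|l\|_\infty^4+\big\||v|^3l^2\big\|_2+\big(\|l\|_\infty+b^{1/4}\big)\|v\|_5^5+\big\||v|^5\big\|_{3/2}\sum_{\nu\le2}\|\partial_nP_\nu l\|_{L^2(\partial\Omega)}. \tag{5.12}$$

**Integration in time.** For $Q\in\mathcal Q_1$, (5.10) and $\|v\|_6\lesssim1$ give $\|v\|_{L^8(Q\times\Omega)}\lesssim1$. Hence $h_Q\lesssim\|v\|^3_{L^4(Q\times\Omega)}$, and $H_{4/3}\lesssim K$. Lemma 5.2(b) with $r=\frac43$ then yields, for every $\nu$,
$$\sum_{Q\in\mathcal Q_1}\|l\|^4_{L^\infty(Q\times\Omega)}+\nu^{-1}\sum_{Q\in\mathcal Q_\nu}\|\partial_nP_\nu l\|^2_{L^\infty(Q;L^2(\partial\Omega))}\lesssim1+K. \tag{5.13}$$
This bounds the integral of the first term in (5.12). The second contributes at most
$$\sum_{Q\in\mathcal Q_1}\|l\|^2_{L^\infty(Q\times\Omega)}\|v\|^2_{L^4(Q\times\Omega)}\|v\|_{Z(Q)}\lesssim1+K.$$
The third contributes $O\big((1+K)^{1/4}H_{4/3}^{3/4}\big)=O(1+K)$.

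For the fourth, use $\||v|^5\|_{3/2}\le\|v\|_4^2\|v\|_6\|v\|_\infty^2$. By (5.10), the integral of this quantity over $Q\in\mathcal Q_\nu$ is $O(\nu^{-1/4}\|v\|^2_{L^4(Q\times\Omega)})$. By Cauchy–Schwarz and (5.13), the fourth term contributes at most
$$C\sum_{\nu\le2}\nu^{1/4}(1+K)^{1/2}K^{1/2}\lesssim1+K.$$

Thus (5.11) reads $K\lesssim\eta(1+K)$. For small $N$ this gives $K\lesssim1$, which is (5.9). Theorems 2.3 and 2.2 follow. ∎

## Appendix

Define
$$\mathcal T(u,v,w)=\big\||\nabla u||vw|+|\nabla v||uw|+|\nabla w||uv|\big\|_{L^2_{t,x}}.$$

**Lemma A.1.** *Under the hypotheses of Theorem 3.1, and for dyadic $K\ge1$,*
$$\mathcal T(u,v,w)\lesssim\|u\|_W^{1/8}\|u\|_X^{7/8}\|v\|_X\|w\|_X,$$
$$\mathcal T(u_{\le1},v_{>K},w)\lesssim K^{-1/4}\|u\|_X\|v\|_X\|w\|_X .$$

*Proof.* Consider dyadic pieces $u_\lambda,v_\mu,w_\nu$. Let $\beta=\max(\mu,\nu)$, and let $q\le1$ be the ratio of the smallest of the three frequencies to the largest. By (3.2),
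$$\|v_\mu w_\nu\nabla u_\lambda\|_2\lesssim\|u_\lambda\|_\infty\big(\|\nabla(v_\mu w_\nu)\|_2+\lambda\|v_\mu w_\nu\|_2\big).$$
Together with (3.3), this gives
$$\mathcal T(u_\lambda,v_\mu,w_\nu)\lesssim\|u_\lambda\|_{L^\infty_{t,x}}\,\beta^{-1/2}(1+\lambda/\beta)\,\|v_\mu\|_X\|w_\nu\|_X .$$
Since $\mathcal T$ is symmetric, we may also place the lowest frequency in $L^\infty$ and use Bernstein's inequality. Hence
$$\mathcal T(u_\lambda,v_\mu,w_\nu)\lesssim\min\big(q^{-3/2}\|u\|_W,\ q^{1/2}\|u\|_X\big)\,\|v_\mu\|_X\|w_\nu\|_X .$$
The minimum is at most $q^{1/4}\|u\|_W^{1/8}\|u\|_X^{7/8}$. In the second estimate $q\lesssim K^{-1}$, so it is $O(q^{1/4}K^{-1/4}\|u\|_X)$. In both cases we sum over $\lambda$, and then over $\mu,\nu$ by Schur's test. ∎

## References

[1] M. Blair, H. Smith, C. Sogge, Strichartz estimates and the nonlinear Schrödinger equation on manifolds with boundary, *Math. Ann.* 354 (2012).

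[2] J. Bourgain, Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case, *J. Amer. Math. Soc.* 12 (1999).

[3] N. Burq, P. Gérard, N. Tzvetkov, On nonlinear Schrödinger equations in exterior domains, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 21 (2004).

[4] S. Chandler-Wilde, I. Graham, S. Langdon, E. Spence, Numerical-asymptotic boundary integral methods in high-frequency acoustic scattering, *Acta Numer.* 21 (2012).

[5] S. Chandler-Wilde, P. Monk, Wave-number-explicit bounds in time-harmonic scattering, *SIAM J. Math. Anal.* 39 (2008).

[6] M. Christ, A. Kiselev, Maximal functions associated to filtrations, *J. Funct. Anal.* 179 (2001).

[7] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$, *Ann. of Math.* 167 (2008).

[8] B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schrödinger equation when $d\ge3$, *J. Amer. Math. Soc.* 25 (2012).

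[9] X. T. Duong, E. M. Ouhabaz, A. Sikora, Plancherel-type estimates and sharp spectral multipliers, *J. Funct. Anal.* 196 (2002).

[10] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, Amer. Math. Soc., 2019.

[11] O. Ivanovici, F. Planchon, On the energy critical Schrödinger equation in 3D non-trapping domains, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 27 (2010); arXiv:0904.4749.

[12] C. Jao, The quintic NLS on perturbations of $\mathbb R^3$, arXiv:1607.03851.

[13] R. Killip, M. Visan, Global well-posedness and scattering for the defocusing quintic NLS in three dimensions, *Anal. PDE* 5 (2012).

[14] R. Killip, M. Visan, X. Zhang, Quintic NLS in the exterior of a strictly convex obstacle, *Amer. J. Math.* 138 (2016).

[15] D. Lafontaine, C. Laurent, On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles, arXiv:2604.15947.

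[16] J. Nečas, *Direct Methods in the Theory of Elliptic Equations*, Springer, 2012.

[17] F. Planchon, On the cubic NLS on 3D compact domains, *J. Inst. Math. Jussieu* 13 (2014).

[18] F. Planchon, L. Vega, Bilinear virial identities and applications, *Ann. Sci. Éc. Norm. Supér.* 42 (2009).

[19] G. Staffilani, D. Tataru, Strichartz estimates for a Schrödinger operator with nonsmooth coefficients, *Comm. Partial Differential Equations* 27 (2002).
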